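\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\Alt}{\operatorname{Alt}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\Sh}{\mathsf{H}}
\newcommand{\Def}{\mathsf{D}}
\newcommand{\gain}{\mathsf{g}}
\newcommand{\wt}{\widetilde}

\title{Near-Optimal $t$-wise Independence of AES-like Ciphers\\ via log-Sobolev Inequalities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine, up to polylogarithmic factors, how many rounds an AES-like cipher with a fixed S-box and independent round keys needs to become approximately $t$-wise independent. The answer is $t$ plus the number of rounds needed for pairwise independence, and the latter is $\wt O(1/\Phi)$ when the wiring has edge expansion $\Phi$. The proof applies a log-Sobolev inequality to many small parts of the state at once. It also gives the optimal depth, up to the same factors, for random reversible circuits on lattices.
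\end{abstract}

\tableofcontents

\section{Introduction}

We ask how many rounds a block cipher with the structure of AES needs before its outputs on any $t$ inputs look jointly uniform.

\begin{definition}[Approximate $t$-wise independence]
A random permutation $g$ of $\{0,1\}^n$ is \emph{$\varepsilon$-approximately $t$-wise independent} if it sends each tuple of $t$ distinct strings to a tuple whose law is within total variation distance $\varepsilon$ of a uniform such tuple.
\end{definition}

Liu, Tessaro and Vaikuntanathan~\cite{LTV21} proposed this property as a provable goal for concrete ciphers, assuming independent round keys. They proved pairwise independence for AES and for other substitution-permutation networks with the inverse S-box, and left the case $t\ge3$ open. The pairwise bounds have since been sharpened by Dinur~\cite{Din26} and by Beyne, Leander and Sch\"utt~\cite{BLS26}. The published results that we know of for $t\ge 3$ all change the cipher. They use secret random S-boxes~\cite{LPTV23}, or delete many of the mixing layers~\cite{LPTV23,LPTV24}, or replace the round function by random public permutations, in which case $t+o(t)$ rounds suffice~\cite{LTV21}.

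A related line of work, begun by Gowers~\cite{Gow96}, studies circuits of random reversible $3$-bit gates. Building on Brodsky and Hoory~\cite{BH08}, Gretta, He and Pelecanos~\cite{GHP24} proved a log-Sobolev inequality for these circuits and showed that $\wt O(nt\log(1/\varepsilon))$ gates suffice when each gate picks its wires at random. Chen et al.~\cite{CHH24} proved spectral gaps that do not depend on $t$. For gates in fixed positions, Gay, He, Kocurek and O'Donnell~\cite{GHKO25} obtained depth $n\cdot\wt O(t^2)$ on a line and $\sqrt n\cdot\wt O(t^3)$ on a grid, with exponentially small error.

There are about $2^{nt}$ tuples, so even a constant spectral gap gives a bound of order $nt$ on the number of rounds. A round key has $n$ bits, so counting forces only about $t$ rounds. We show that counting and pairwise independence are the only obstacles.

We consider ciphers whose state is divided into words, and the words into columns of constant size. A round adds a key, applies the S-box to each word, mixes each column linearly, and permutes the words. We call the word permutation the \emph{layout}. Its graph joins two words if they share a column in the current round or in the previous one, and $\Phi$ denotes the edge expansion of this graph. The S-box and the mixing matrix must satisfy mild conditions (Definition~\ref{def:column}), which hold for AES. We also allow a uniformly random gate on each column in their place. Let $r(t,\varepsilon)$ be the least number of rounds that gives $\varepsilon$-approximate $t$-wise independence, and let $r(t)=r(t,1/4)$.

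\begin{theorem}\label{thm:main}
For each admissible column map there are constants $c,C>0$ such that, for all large $n$, all connected layouts on $n$ bits, and all $2\le t\le 2^n/3$,
\[
\max\{r(2),ct\}\le r(t)\le C\bigl(r(2)\log(nt)+t\log^7(nt)\bigr)
\qquad\text{and}\qquad r(2)\le \frac{\log^C n}{\Phi}.
\]
In particular $r(t,\varepsilon)=\wt O\bigl((t+1/\Phi)\log(1/\varepsilon)\bigr)$ for $\varepsilon\le 1/4$, where a tilde hides powers of $\log(nt)$.
\end{theorem}

\begin{corollary}\label{cor:examples}
In the same range of $t$, the following hold.
\begin{enumerate}
\item With the AES S-box and MixColumns and an expanding layout, $r(t)=\wt\Theta(t)$.
\item For Rijndael with $n$-bit blocks and the row shifts of AES, $r(t)=\wt\Theta(t+n)$.
\item For $d$-dimensional lattice layouts with $d$ fixed, $r(t)=\wt\Theta(t+n^{1/d})$. This includes local circuits of random $3$-bit gates on a ring and on a two-dimensional torus.
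\end{enumerate}
\end{corollary}

These results are asymptotic in the block length. The constants depend on the S-box and the column size, and they are far too large to say anything about the ten rounds of AES-128. As in~\cite{GHP24}, the factor $\log(1/\varepsilon)$ is multiplicative, so the improvement over~\cite{GHKO25} concerns errors that are not too small. Layouts with a disconnected graph, such as large butterflies, are not covered.

\subsection{Proof overview}

The plan comes from~\cite{GHP24}. Their argument waits until the tuple is in a \emph{generic state}, a notion from~\cite{BH08}, and then combines log-Sobolev inequalities on blocks of logarithmic size. In their chain, one step touches one block. In a cipher, one round touches every block, and we need to collect entropy from all of them together. We must also do this without random gates, because the only randomness is in the keys.

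We first work on a \emph{cluster}, a connected set of $O(\log nt)$ words. Let $f$ be the density of the tuple. If the keys near the cluster add little entropy over four rounds, then $\sqrt f$ is almost invariant under each of these key additions. Every reversible gate on the cluster is a short product of them, so $\sqrt f$ is almost invariant under those gates too. The log-Sobolev inequality of~\cite{GHP24} then shows that $f$ has little entropy left to gain on the cluster. No layer of the cipher has to be deleted for this. The passage from a sequence of projections to almost invariance is a classical analogue of the quantum union bound~\cite{Gao15}.

Next we combine the clusters. Keys in distant light cones commute, so we can move all the selected cones to the start of the four rounds. The bound for one cluster compares its cone with an operation that randomizes the cluster completely with probability $1/\wt O(t)$, and comparisons of this type tensorize (see~\cite{PW17}). Hence four rounds gain a $1/\wt O(t)$ fraction of the entropy that randomizing \emph{all} clusters would gain. Logarithmic patches and entropy decay have also been used to build shallow unitary designs~\cite{SHH25,LaR25}.

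Once the cipher is pairwise independent, the $t$ strings are very likely to be distinct on every cluster. Randomizing all clusters then makes the tuple almost uniform, so $\wt O(t)$ further rounds suffice.

Finally, we bound $r(2)$ with the same entropy inequality. For two strings, it produces entropy in proportion to the boundary of the region where they differ. A small region cannot hold much entropy, so the region must keep growing.

\section{Preliminaries}

\paragraph{Notation.} Let $\Theta_{t,n}$ be the set of $t$-tuples of distinct $n$-bit strings, with uniform measure $\pi$. A permutation of $\{0,1\}^n$ acts on $\Theta_{t,n}$ entry by entry. Densities and the norm $\|\cdot\|$ of $L^2$ are taken with respect to $\pi$. Logarithms are natural. Implied constants, including those in $\lesssim$ and $\gtrsim$, depend only on the column map. We assume throughout that $n$ is large.

\subsection{Entropy and mixing time}

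For $f\ge0$ put $\Ent f=\E_\pi[f\log f]-\E_\pi f\log\E_\pi f$. If $f$ is a density, then $\Ent f\le nt$, and its total variation distance from $\pi$ is at most $\sqrt{\Ent f/2}$ by Pinsker's inequality. For a group $\Gamma$ of permutations, let $E_\Gamma f$ be the average of $f$ over $\Gamma$-orbits, and define
\[
\Ent_\Gamma f=\Ent f-\Ent(E_\Gamma f)=D(f\,\|\,E_\Gamma f),\qquad\text{where } D(f\,\|\,g)=\E_\pi[f\log(f/g)].
\]
This is nonnegative. It equals the $\pi$-weighted average of the entropies of $f$ on the orbits.

\begin{fact}\label{fact:entropy}
Let $f\ge0$, and let $\Gamma$ and $\Gamma'$ commute elementwise. Then
\[
\text{\rm(i)}\ \ \bigl\|\sqrt f-\sqrt{E_\Gamma f}\bigr\|^2\le\Ent_\Gamma f,
\qquad
\text{\rm(ii)}\ \ \Ent_{\Gamma\Gamma'}f\le\Ent_\Gamma f+\Ent_{\Gamma'}f.
\]
\end{fact}
\begin{proof}
For (i), integrate $u\log(u/v)\ge2(u-\sqrt{uv})$ with $u=f$ and $v=E_\Gamma f$. For (ii), write $\Ent_{\Gamma\Gamma'}f=\Ent_\Gamma f+D(E_\Gamma f\,\|\,E_\Gamma E_{\Gamma'}f)$ and apply data processing to the last term.
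\end{proof}

The rounds of our ciphers are independent and identically distributed, and they preserve $\pi$. So the distance from $\pi$ never increases, and by~\cite[Section 4.5]{LP17},
\begin{equation}\label{eq:amplify}
r(t,\varepsilon)\le r(t)\lceil\log_2(1/\varepsilon)\rceil .
\end{equation}

\subsection{The log-Sobolev inequality and comparison}

Given a function $\varphi$, the \emph{displacement} of a permutation $g$ is $|g|_\varphi=\|\varphi\circ g-\varphi\|$. It satisfies $|gh|_\varphi\le|g|_\varphi+|h|_\varphi$, which is the only form of the comparison method that we need.

A \emph{width-$2$ gate} adds a Boolean function of two bits to a third bit. The following says that the chain which applies a uniformly random such gate has log-Sobolev constant $\Omega(1/(\ell^3t))$ on $\ell$ bits.

\begin{theorem}[{\cite[Section 3]{GHP24}}]\label{thm:ghp}
There are absolute constants $C$ and $\ell_0$ such that, for $\ell\ge\ell_0$, $1\le t\le2^\ell/3$ and $f\ge0$ on $\Theta_{t,\ell}$,
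\[
\Ent f\le C\ell^3t\cdot\E_\gamma|\gamma|^2_{\sqrt f},
\]
where $\gamma$ is a uniformly random width-$2$ gate on $\ell$ bits.
\end{theorem}

\section{The Markov chains}

Fix $b\ge1$ and $m\ge2$. A \emph{word} has $b$ bits, and a \emph{column} has $m$ words.

\begin{definition}[Admissible column map]\label{def:column}
A \emph{column map} is a random permutation $g_0\circ h$ of the values of a column, where $g_0$ is fixed and $h$ is uniform in a group $H$. It is \emph{admissible} in each of two cases.
\begin{itemize}
\item \emph{Keyed.} Here $b\ge4$, the group $H$ consists of all translations, and $g_0(x)=M(S(x_1),\dots,S(x_m))$ for a permutation $S$ of $\F_2^b$ and an invertible $\F_2$-linear map $M$. We require:
\begin{itemize}
\item[(A1)] the translations of $\F_2^b$ and their conjugates by $S$ generate a group containing $\Alt(\F_2^b)$;
\item[(A2)] for every $\alpha\ne0$, the function $x\mapsto S(x+\alpha)+S(x)$ is not constant;
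\item[(A3)] every $b\times b$ block of $M$ and of $M^{-1}$ is invertible.
\end{itemize}
\item \emph{Random gate.} Here $bm\ge3$, the map $g_0$ is the identity, and $H$ is the full symmetric group.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:aes}
The AES S-box and MixColumns form an admissible keyed column map.
\end{lemma}
\begin{proof}
The S-box has maximum differential probability $4/256$, and MixColumns and its inverse have no zero entries over $\F_{256}$~\cite{DR02}. This gives (A2) and (A3). Condition (A1) is implicit in~\cite{LPTV24}, and we give a short proof using an identity that goes back to Carlitz~\cite{Car53}.

The S-box is $\iota(x)=x^{254}$ followed by an affine map. So the group in (A1) is generated by $T_a(x)=x+a$ and $U_a=\iota T_a\iota$. For $z\ne0$, the involution $I_z(x)=z^2\iota(x)$ satisfies $I_zT_aI_z=U_{a/z^2}$, so it normalizes this group. The element $T_zU_{1/z}T_z$ exchanges $0$ and $z$ and sends every other $x$ to $z^2/x$. It therefore equals $I_z\circ(0\ z)$. Thus every transposition $(0\ z)$ normalizes the group. A nontrivial normal subgroup of the symmetric group on $256$ points contains the alternating group.
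\end{proof}

\begin{definition}[Cipher chain]
Let the state consist of $k$ words divided into $k/m$ columns, so that $n=bk$. A \emph{layout} is a permutation $\sigma$ of the word positions. One \emph{round} applies an independent copy of the column map to each column and then moves word $i$ to position $\sigma(i)$. The \emph{cipher chain} $X_0,X_1,\dots$ on $\Theta_{t,n}$ applies one round per step.
\end{definition}

ShiftRows commutes with the S-box layer. So Rijndael with independent round keys has this form, up to fixed permutations at its two ends.

\begin{definition}[Layout graph]
The graph $G$ on the $k$ words joins $i$ and $j$ if both lie in $c$, or both lie in $\sigma(c)$, for some column $c$. Let $\Phi$ be the minimum, over nonempty sets $W$ of at most $k/2$ words, of the number of edges leaving $W$ divided by $|W|$. The layout is \emph{connected} if $G$ is. A \emph{cluster} is a set of words that induces a connected subgraph of $G$.
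\end{definition}

We only consider connected layouts. The degrees in $G$ are at most $2m$, and $1/n\le\Phi\le2m$.

We analyze four rounds at a time, numbered $-1,0,1,2$, and express all their keys in the coordinates at the input of round $0$. Let $R$ be the round in which every $h$ is the identity, and let $H_c$ be $H$ acting on column $c$. A \emph{site} is a pair $v=(s,c)$ of a round and a column. Its \emph{key group} is
\[
H_v=R^{-s}H_cR^s .
\]
Draw an arc from $(s,c)$ to $(s+1,c')$ when $\sigma(c)$ meets $c'$. Distances between sites ignore the directions of arcs. Each site has at most $2m$ neighbours.

\begin{fact}\label{fact:cones}
The group $H_v$ reads and changes only columns $c$ such that $(0,c)$ is within distance $2$ of $v$. If $u\ne v$ and no directed path joins them, then $H_u$ and $H_v$ commute elementwise.
\end{fact}
\begin{proof}
If $g$ involves only a set $W$ of words, then $R^{-1}gR$ involves only the columns that meet $\sigma^{-1}(W)$. Similarly, $RgR^{-1}$ involves only the images under $\sigma$ of the columns that meet $W$. Iterating gives the first claim. For the second, pass to the coordinates of the earlier site. The two groups then involve disjoint sets of columns.
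\end{proof}

Let $E_s$ average over all key groups of round $s$, and put $K=E_2E_1E_0E_{-1}$. The identity
\[
Rh_2Rh_1Rh_0Rh_{-1}=R^3\,(R^{-2}h_2R^2)(R^{-1}h_1R)\,h_0\,(Rh_{-1}R^{-1})\,R
\]
shows that the densities $f_j$ of $R(X_{4j})$ satisfy
\begin{equation}\label{eq:step}
f_{j+1}=(Kf_j)\circ R^{-4},\qquad\text{so}\qquad\Ent f_{j+1}=\Ent(Kf_j).
\end{equation}

For a cluster $B$, let $\Gamma(B)$ be the group of all permutations of the values of its $b|B|$ bits. For a family $\cB$ of disjoint clusters, let $\Gamma(\cB)=\prod_{B\in\cB}\Gamma(B)$. Call a cluster \emph{large} if it has at least $\max\{\ell_0,\log_2(3t)\}$ bits. The next inequality drives both halves of Theorem~\ref{thm:main}. We derive it now from lemmas proved in the following two sections.

\begin{theorem}\label{thm:production}
Let $\cB$ be a family of disjoint large clusters, each with at most $J$ words. For every $f\ge0$ on $\Theta_{t,n}$,
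\[
\Ent f-\Ent(Kf)\gtrsim\frac{1}{tJ^6}\Ent_{\Gamma(\cB)}f .
\]
\end{theorem}
\begin{proof}
Lemma~\ref{lem:colour} splits $\cB$ into $O(J)$ separated families $\cB_i$. Then
\[
\Ent f-\Ent(Kf)
\underset{\text{Lemma~\ref{lem:parallel}}}{\gtrsim}\frac{\max_i\Ent_{\Gamma(\cB_i)}f}{tJ^5}
\gtrsim\frac{\sum_i\Ent_{\Gamma(\cB_i)}f}{tJ^6}
\underset{\text{Fact~\ref{fact:entropy}(ii)}}{\ge}\frac{\Ent_{\Gamma(\cB)}f}{tJ^6}.\qedhere
\]
\end{proof}

\section{The Entropy Produced on One Cluster}

This section transfers Theorem~\ref{thm:ghp} from random gates to the keys near a cluster. The first step is to build gates out of keys. Generation results of this kind are well known for Rijndael-like ciphers~\cite{SW08}. We need a local version.

\begin{lemma}\label{lem:column}
Let $c$ be a column. Every width-$2$ gate on $c$ is a product of $O(1)$ elements of key groups within distance $2$ of $(0,c)$. The same holds for gates on $\sigma(c)$, with $(-1,c)$ in place of $(0,c)$.
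\end{lemma}
\begin{proof}
For random gates, $H_{(0,c)}$ and $H_{(-1,c)}$ are the full symmetric groups on $c$ and $\sigma(c)$, and there is nothing to prove. Consider the keyed case.

A translation just before an S-box is part of the key of that round. A translation just after it passes through $M$ and $\sigma$ and becomes part of the next key. By (A1), every even permutation of a single word, applied at the input or the output of an S-box, is therefore a product of $O(1)$ nearby key elements. Apply this to the S-boxes of $(0,c)$ and to the S-boxes of round $1$ that receive its words. We obtain $\Alt(\F_2^b)$ on each word of the column, both just before $M$ and just after $M$, using only sites within distance $2$ of $(0,c)$.

We claim that these $2m$ subgroups generate the alternating group on the column. Write $V=V_1\oplus\dots\oplus V_m$ for the column just before $M$. For a vector $v$ and a linear functional $\psi$ with $\psi(v)=0$, put $F_{v,\psi}(x)=x+\psi(x)v$. Since $b\ge4$, all linear maps and all width-$2$ gates within one word are even, so they are available on both sides of $M$.

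Fix words $i\ne j$ and a nonzero functional $\psi$ of word $i$. Choose $v\ne0$ with $\psi(v)=0$ and $Mv$ supported on word $1$. By (A3), $v_j\ne0$. Also by (A3), the map $u\mapsto(Mu)_1$ is injective on $V_i$. So some $u\in V_i$ has $\psi(u)=0$ and $(Mu)_1\notin\{0,(Mv)_1\}$. Choose a functional $\psi'$ of $(Mx)_1$ with $\psi'(v)=0$ and $\psi'(u)=1$. The map $F_{u,\psi}$ acts within one word before $M$, and $F_{v,\psi'}$ acts within one word after $M$. Direct substitution gives
\[
(F_{v,\psi'}F_{u,\psi})^2=F_{v,\psi}.
\]
Conjugate $F_{v,\psi}$ by an element of $\GL(V_j)$ that moves $v_j$, and multiply the result by $F_{v,\psi}$. This gives $F_{w,\psi}$ for some nonzero $w\in V_j$. Conjugating by $\GL(V_i)\times\GL(V_j)$ gives every CNOT gate from word $i$ to word $j$. We thus have all permutations of the bit positions, and hence all width-$2$ gates on the column. These generate the alternating group~\cite{CG75}, which proves the claim.

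The column has constant size, so each element of its alternating group is a product of $O(1)$ generators. This group is normal in the symmetric group of the column, so it is unchanged when we pass to the coordinates before the S-boxes. It contains the width-$2$ gates on $c$. The same argument one round earlier, conjugated by $R$, handles $\sigma(c)$.
\end{proof}

\begin{definition}[Cone of a cluster]
The \emph{base} of a cluster $B$ is the set of sites $(0,c)$ with $c$ meeting $B$. Its \emph{cone} $P_B$ consists of the sites within distance $3$ of the base, together with all their ancestors along arcs. Let $K_B$ be defined like $K$, but averaging only over the key groups of sites in $P_B$.
\end{definition}

Every site of $P_B$ is within distance $6$ of the base.

\begin{lemma}\label{lem:local}
For every large cluster $B$ and every $f\ge0$,
\[
\Ent_{\Gamma(B)}f\lesssim t|B|^5\bigl(\Ent f-\Ent(K_Bf)\bigr).
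\]
\end{lemma}
\begin{proof}
Put $\delta^2=\Ent f-\Ent(K_Bf)$ and $\varphi=\sqrt f$. Let $f^{(0)}=f,f^{(1)},\dots,f^{(4)}=K_Bf$ be the functions obtained after each of the four rounds of $K_B$. By Fact~\ref{fact:entropy}(i) and Cauchy--Schwarz,
\[
\sum_{i=1}^4\Bigl\|\sqrt{f^{(i)}}-\sqrt{f^{(i-1)}}\Bigr\|\le2\delta .
\]
An element $h$ of a key group in $P_B$ leaves one of the functions $f^{(i)}$ invariant. Hence $|h|_\varphi\le2\|\varphi-\sqrt{f^{(i)}}\|\le4\delta$.

By Lemma~\ref{lem:column}, every width-$2$ gate inside a set $c$ or $\sigma(c)$ that meets $B$ has displacement $O(\delta)$. So does every exchange of two bits in such a set, since it is a product of three CNOT gates. As $B$ is connected, $O(|B|)$ of these exchanges move any three bits of $B$ into one column that meets $B$. Therefore every width-$2$ gate $\gamma$ on $B$ satisfies
\[
|\gamma|_\varphi\lesssim|B|\,\delta .
\]

An orbit of $\Gamma(B)$ on $\Theta_{t,n}$ is specified by the bits outside $B$ and by which of the $t$ strings agree on $B$. As a set with a $\Gamma(B)$-action, it is a copy of $\Theta_{t',b|B|}$ for some $t'\le t$. Apply Theorem~\ref{thm:ghp} on each orbit and average over orbits. This gives
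\[
\Ent_{\Gamma(B)}f\lesssim t|B|^3\,\E_\gamma|\gamma|_\varphi^2\lesssim t|B|^5\delta^2.\qedhere
\]
\end{proof}

\section{The Entropy Produced on Many Clusters}

We now show that distant clusters can use the same four rounds at no extra cost. Call a family of clusters \emph{separated} if their bases are at pairwise distance more than $12$.

\begin{lemma}\label{lem:colour}
A family of disjoint clusters with at most $J$ words each is a union of $O(J)$ disjoint separated families.
\end{lemma}
\begin{proof}
There are $O(J)$ sites within distance $12$ of a given base, and each lies in at most $m$ bases. Colour the clusters greedily.
\end{proof}

\begin{lemma}\label{lem:parallel}
Let $\cB=\{B_1,\dots,B_p\}$ be a separated family of large clusters with at most $J$ words each. For every $f\ge0$,
\[
\Ent f-\Ent(Kf)\gtrsim\frac{1}{tJ^5}\Ent_{\Gamma(\cB)}f .
\]
\end{lemma}
\begin{proof}
Write $K_i=K_{B_i}$ and $A_i=E_{\Gamma(B_i)}$. The cones $P_{B_i}$ are disjoint and closed under taking ancestors. So no directed path joins two different cones, and no directed path enters a cone from outside. Fact~\ref{fact:cones} now has three consequences.
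\begin{itemize}
\item The operators $K_i$ commute with each other.
\item For $i\ne j$, the operator $K_j$ involves no word of $B_i$, so it commutes with $A_i$.
\item The key group of a site outside all cones commutes with that of every cone site in the same or a later round. So $K=K_{\mathrm{rest}}K_1\cdots K_p$, where $K_{\mathrm{rest}}$ is a product of averaging operators.
\end{itemize}
In particular, $\Ent(Kf)\le\Ent(K_1\cdots K_pf)$.

By Lemma~\ref{lem:local}, there is a $\theta\in(0,1]$ with $\theta\gtrsim1/(tJ^5)$ such that, for all $i$ and all $g\ge0$,
\begin{equation}\label{eq:erasure}
\Ent(K_ig)\le(1-\theta)\Ent g+\theta\Ent(A_ig).
\end{equation}
It suffices to prove that, for all $f\ge0$,
\[
\Ent(K_1\cdots K_pf)\le(1-\theta)\Ent f+\theta\Ent(A_1\cdots A_pf).
\]
We use induction on $p$, the case $p=1$ being~\eqref{eq:erasure}. Put $K'=K_2\cdots K_p$ and $A'=A_2\cdots A_p$. Apply~\eqref{eq:erasure} to $K'f$, and then the induction hypothesis to $f$ and to $A_1f$:
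\begin{align*}
\Ent(K_1K'f)&\le(1-\theta)\Ent(K'f)+\theta\Ent(K'A_1f)\\
&\le(1-\theta)^2\Ent f+\theta(1-\theta)\bigl(\Ent(A'f)+\Ent(A_1f)\bigr)+\theta^2\Ent(A_1A'f).
\end{align*}
Fact~\ref{fact:entropy}(ii) says that $\Ent(A'f)+\Ent(A_1f)\le\Ent f+\Ent(A_1A'f)$. Substituting this completes the induction.
\end{proof}

\section{From Pairs to \texorpdfstring{$t$}{t}-Tuples via Generic States}

Theorem~\ref{thm:production} controls the entropy within the orbits of $\Gamma(\cB)$. After pairwise independence is reached, a single orbit carries almost all the probability, and this control is enough.

\begin{lemma}\label{lem:partition}
For $1\le J\le k$, the words can be partitioned into clusters with sizes between $J$ and $(2m+1)J$.
\end{lemma}
\begin{proof}
Root a spanning tree of $G$. While at least $J$ vertices remain, choose a deepest vertex whose subtree has at least $J$ vertices, and remove this subtree as a cluster. It has at most $1+2m(J-1)$ vertices. The vertices left at the end are connected and fewer than $J$. Add them to an adjacent cluster.
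\end{proof}

\begin{definition}[Generic states]
Given a partition $\cB$ into clusters, a tuple is \emph{generic} if its $t$ strings are pairwise distinct on each cluster.
\end{definition}

The generic tuples form one orbit of $\Gamma(\cB)$.

\begin{theorem}\label{thm:generic}
For $2\le t\le2^n/3$, we have $r(t)\lesssim r(2)\log(nt)+t\log^7(nt)$.
\end{theorem}
\begin{proof}
Put $J=\lceil20\log_2(nt)\rceil$. If $J\le k$, take $\cB$ from Lemma~\ref{lem:partition}. Otherwise let $\cB$ have the single cluster of all words, in which case every tuple is generic. In both cases the clusters are large and have $O(J)$ words. Put $\Gamma=\Gamma(\cB)$.

Fix $X_0$, and let $f_j$ be the density of $R(X_{4j})$. Suppose that $4j\ge r(2,(nt)^{-20})$. By~\eqref{eq:amplify}, this threshold is $O(r(2)\log(nt))$. Any two strings of $R(X_{4j})$ are then within distance $(nt)^{-20}$ of a uniform distinct pair. So they agree on a given cluster with probability at most $2(nt)^{-20}$. By a union bound, the tuple fails to be generic with probability at most $\eta=(nt)^{-10}$. The same bound holds under $\pi$.

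Let $\nu$ be the law of the tuple. The generic orbit has $\pi$-measure at least $1-\eta$, and every orbit has $\pi$-measure at least $2^{-nt}$. Summing over orbits $O$,
\[
\Ent(E_\Gamma f_j)=\sum_O\nu(O)\log\frac{\nu(O)}{\pi(O)}\le\log\frac1{1-\eta}+\eta nt\le\frac1{32}.
\]
Thus $\Ent_\Gamma f_j\ge\Ent f_j-1/32$. Theorem~\ref{thm:production} and~\eqref{eq:step} give
\[
\Ent f_{j+1}-\tfrac1{32}\le(1-\theta)\bigl(\Ent f_j-\tfrac1{32}\bigr),\qquad\text{with }\theta\gtrsim\frac1{tJ^6}.
\]
The entropy starts at no more than $nt$, so it is at most $1/16$ after $\lceil\theta^{-1}\log(32nt)\rceil$ such steps. By Pinsker's inequality, the distance from $\pi$ is then less than $1/4$.
\end{proof}

\section{Fast Mixing of Pairs via Expansion}

It remains to bound $r(2)$, so in this section $t=2$. The group $H$ contains all translations of a column. Hence the law of a pair after one round depends only on the difference of the two inputs. The difference therefore evolves as a Markov chain on nonzero strings, and this chain is doubly stochastic. Let $Q$ be its transition matrix over four rounds, and let $d_0,d_1,\dots$ be a trajectory of $Q$.

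For a law $\mu$ on differences, write $\Sh(\mu)$ for its Shannon entropy, and define its \emph{deficit} and its \emph{gain} by
\[
\Def(\mu)=\log(2^n-1)-\Sh(\mu),\qquad\gain(\mu)=\Sh(\mu Q)-\Sh(\mu).
\]
Draw $d\sim\mu$ and an independent uniform string $x$, and let $f_\mu$ be the density of the pair $(Rx,R(x+d))$. Then $\Ent f_\mu=\Def(\mu)$. By~\eqref{eq:step} and data processing, $\Def(\mu Q)\le\Ent(Kf_\mu)$. So
\begin{equation}\label{eq:gain}
\gain(\mu)\ge\Ent f_\mu-\Ent(Kf_\mu).
\end{equation}

Put $J=\lceil20\log_2n\rceil$, and fix a partition $\cB$ into $p$ clusters as in Lemma~\ref{lem:partition}. Let $a(d)$ count the columns on which $d$ is nonzero. Call a cluster \emph{active} if $Rx$ and $R(x+d)$ differ on it, and let $A$ count the active clusters. Each column counted by $a(d)$ yields between $1$ and $m$ differing words, so
\begin{equation}\label{eq:active}
\frac{a(d)}{(2m+1)J}\le A\le m\,a(d).
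\end{equation}
We will also use that at most $(2^{bm}n)^u$ differences have $a(d)\le u$. Throughout this section, $\lambda=\log^Cn$ for a sufficiently large constant $C$.

\begin{lemma}\label{lem:boundary}
For every law $\mu$ on differences,
\begin{align}
\E\min\{A,p-A\}&\le\frac\lambda\Phi\bigl(\gain(\mu)+n^{-10}\bigr),\label{eq:boundary}\\
\Def(\mu)&\le\lambda\,\gain(\mu)+\lambda\,\E(p-A)+n^{-10}.\label{eq:deficit}
\end{align}
\end{lemma}
\begin{proof}
Call two clusters adjacent if an edge of $G$ joins them. Each cluster is adjacent to $O(J)$ others, so the adjacent pairs can be split into $O(J)$ matchings.

Fix one matching. Merge each of its pairs into a single cluster, and let $\Gamma'$ be the group of the resulting family. Let $Z$ count the matched pairs with exactly one active member. Under the uniform law on an orbit of $\Gamma'$, the merged clusters are independent, and each contributes to $Z$ with probability at most $2\cdot2^{-J}$. So under any $\Gamma'$-invariant law,
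\[
\log\E e^Z\le2e\,p\,2^{-J}\le n^{-18}.
\]
Apply this to the density $E_{\Gamma'}f_\mu$. The variational formula for relative entropy gives, under $f_\mu$,
\[
\E Z\le\Ent_{\Gamma'}f_\mu+n^{-18}\lesssim J^6\,\gain(\mu)+n^{-18}.
\]
The last step uses Theorem~\ref{thm:production} and~\eqref{eq:gain}.

At least $\Phi\min\{A,p-A\}$ edges of $G$ join an active cluster to an inactive one, and each adjacent pair accounts for $O(J)$ edges. Summing the bound on $\E Z$ over the matchings proves~\eqref{eq:boundary}.

For~\eqref{eq:deficit}, put $\Gamma=\Gamma(\cB)$ and write $\Def(\mu)=\Ent_\Gamma f_\mu+\Ent(E_\Gamma f_\mu)$. The first term is $O(J^6\gain(\mu))$, again by Theorem~\ref{thm:production}. The second is at most $\E\log(1/\pi(O))$, where $O$ is the orbit of the pair. This orbit is determined by the set of active clusters, and
\[
\pi(O)=\frac{\prod_{B\text{ active}}(2^{b|B|}-1)}{2^n-1}\ge(1-2^{-J})^p\,2^{-b(2m+1)J(p-A)}.
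\]
Taking logarithms finishes the proof.
\end{proof}

The next two lemmas show that a difference is unlikely to shrink much and is likely to double.

\begin{lemma}\label{lem:shrink}
If $a(d_0)\ge a$ and $j\ge1$, then $\Pr[a(d_j)<a/\lambda]\le n^{-10}$.
\end{lemma}
\begin{proof}
We may assume $a>\lambda$, since $a(d_j)\ge1$. In the first round, the nonzero columns have independent output differences. None of these is deterministic, by (A2) in the keyed case and directly for random gates. So every difference has probability at most $e^{-ca}$ after one round, for a constant $c>0$. Doubly stochastic steps preserve this bound. The probability in question is thus at most $(2^{bm}n)^{a/\lambda}e^{-ca}\le n^{-10}$.
\end{proof}

\begin{lemma}\label{lem:double}
Put $\ell=\lceil\lambda^5/\Phi\rceil$. Suppose $1\le a\le p/(4m)$ and $a(d_0)\ge a$. With probability at least $1-1/n$, some $j\le\ell$ has $a(d_j)\ge2a$.
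\end{lemma}
\begin{proof}
Let $\tau$ be the first $j\ge1$ with $a(d_j)\ge2a$, and suppose that $\Pr[\tau>\ell]>1/n$. For $1\le j\le\ell$, let $\mu_j$ be the law of $d_j$ conditioned on $\tau>j$. We bound the total gain of these laws from both sides.

Under $\mu_j$ we have $A\le2ma\le p/2$. By Lemma~\ref{lem:shrink}, we also have $a(d)\ge a/\lambda$ except with probability $n^{-9}$. So~\eqref{eq:active} gives $\E\min\{A,p-A\}=\E A\ge a/\lambda^2$. Since $\Phi\ge1/n$, inequality~\eqref{eq:boundary} yields
\begin{equation}\label{eq:lower}
\gain(\mu_j)\ge\frac{\Phi a}{2\lambda^3}.
\end{equation}

For $j<\ell$, put $\eta_j=\Pr[\tau=j+1\mid\tau>j]$, so that $\mu_jQ=(1-\eta_j)\mu_{j+1}+\eta_j\nu_j$ for some law $\nu_j$. All these laws are supported on differences with $a(d)\le2m^4a$. They therefore have entropy at most $\lambda a$. The binary entropy of $\eta$ is at most $\eta\log(e/\eta)\le\eta\log(e\ell)+1/\ell$, so
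\[
\Sh(\mu_jQ)\le\Sh(\mu_{j+1})+\eta_j\bigl(\lambda a+\log(e\ell)\bigr)+1/\ell .
\]
Our assumption gives $\prod_j(1-\eta_j)>1/n$, and hence $\sum_j\eta_j\le\log n$. Subtract $\Sh(\mu_j)$ and sum over $j$. The entropies telescope, leaving
\[
\sum_{j=1}^{\ell-1}\gain(\mu_j)\le\lambda a+\bigl(\lambda a+\log(e\ell)\bigr)\log n+1\lesssim\lambda a\log n .
\]
By~\eqref{eq:lower}, the left side is $\Omega(\lambda^2a)$. This is a contradiction.
\end{proof}

\begin{theorem}\label{thm:pairs}
We have $r(2)\lesssim\lambda^5\log n/\Phi$.
\end{theorem}
\begin{proof}
Apply Lemma~\ref{lem:double} with $a=1,2,4,\dots$, using the strong Markov property. Except with probability $(\log_2n)/n$, the chain reaches a difference with $a(d)\ge p/(4m)$ within $\ell\log_2n$ steps.

Restart the chain from such a difference, and let $\mu_j$ now be the law of $d_j$. For $j\ge1$, Lemma~\ref{lem:shrink} and~\eqref{eq:active} give $A\ge p/\lambda^2$ except with probability $n^{-10}$. On this event, $p-A\le\lambda^2\min\{A,p-A\}$. Therefore
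\[
\E(p-A)\le\lambda^2\,\E\min\{A,p-A\}+n^{-9}.
\]
Combining this with both parts of Lemma~\ref{lem:boundary},
\[
\Def(\mu_j)\le\frac{\lambda^5}\Phi\,\gain(\mu_j)+n^{-8}=\frac{\lambda^5}\Phi\bigl(\Def(\mu_j)-\Def(\mu_{j+1})\bigr)+n^{-8}.
\]
So $\Def(\mu_j)-n^{-8}$ contracts by the factor $1-\Phi/\lambda^5$ at each step. As $\Def(\mu_1)\le n$, the deficit is at most $1/100$ after $O(\ell\log n)$ steps, and it stays so afterwards.

By Pinsker's inequality, the original difference chain is within $1/10+(\log_2n)/n\le1/4$ of uniform after $O(\ell\log n)$ steps in total. One more round gives the same bound for the pair, whose law depends only on the preceding difference.
\end{proof}

We can now collect the results stated in the introduction.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The upper bounds are Theorems~\ref{thm:generic} and~\ref{thm:pairs}, and~\eqref{eq:amplify} gives the dependence on $\varepsilon$. Projecting a tuple onto two of its strings shows that $r(t)\ge r(2)$.

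One round has at most $|H|^{k/m}=2^{O(n)}$ outcomes. So $r$ rounds send a fixed tuple to at most $2^{O(nr)}$ tuples. To be within distance $1/4$ of $\pi$, they must reach at least $\frac34|\Theta_{t,n}|\ge\frac34\,2^{(n-1)t}$ tuples. Hence $r(t)\gtrsim t$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:examples}]
The AES column map is admissible by Lemma~\ref{lem:aes}. A family of layouts is \emph{expanding} if $\Phi=\Omega(1)$, and for these the first item is immediate. For an example, let the words be the edges of a $4$-regular bipartite expander. Let its left vertices define the columns $c$, and its right vertices the sets $\sigma(c)$. Then $G$ is the line graph of the expander.

By a \emph{lattice layout} we mean that the words are the points of a torus $(\mathbb Z/L)^d$, and that three quantities are bounded independently of $L$:
\begin{itemize}
\item the diameter of each column in the torus;
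\item the distance by which $\sigma$ moves each word;
\item the distance in $G$ between neighbouring points of the torus.
\end{itemize}
The implied constants may depend on these bounds and on $d$. The torus has edge expansion $\Omega(1/L)$, and its edges can be routed in $G$ with bounded congestion. So $\Phi=\Omega(1/L)$. Conversely, take two inputs that differ in one word. For a small constant $c$, they still agree on half of the words after $cL$ rounds, so $r(2)=\Omega(L)$. Since $L=\Theta(n^{1/d})$, the third item follows.

Rijndael, with its bytes listed column by column, is a lattice layout with $d=1$. This gives the second item.

For random $3$-bit gates, take $b=1$, $m=3$ and $L$ divisible by $3$. On a ring, let the columns be intervals and let $\sigma$ shift by one place. On the two-dimensional torus, let the columns be the sets $z+\{(0,0),(1,0),(0,1)\}$ with $z_1\equiv z_2\pmod3$, and let $\sigma$ shift by $(1,0)$. The image of the column at $z$ meets the columns at $z$, $z+(2,-1)$ and $z+(1,1)$. These two steps generate the lattice of column positions, so this is a lattice layout. In both examples, shifting the state is equivalent to keeping the wires in place and shifting the pattern of gates.
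\end{proof}

\begin{thebibliography}{GHKO25}

\bibitem[BH08]{BH08}
A.~Brodsky and S.~Hoory. Simple permutations mix even better. \emph{Random Structures \& Algorithms} 32, 2008.

\bibitem[BLS26]{BLS26}
T.~Beyne, G.~Leander and I.~Sch\"utt. Pairwise independence of AES-like block ciphers. EUROCRYPT 2026. IACR ePrint 2025/1495.

\bibitem[Car53]{Car53}
L.~Carlitz. Permutations in a finite field. \emph{Proc. Amer. Math. Soc.} 4, 1953.

\bibitem[CG75]{CG75}
D.~Coppersmith and E.~Grossman. Generators for certain alternating groups with applications to cryptography. \emph{SIAM J. Appl. Math.} 29, 1975.

\bibitem[CHH+24]{CHH24}
C.-F.~Chen, J.~Haah, J.~Haferkamp, Y.~Liu, T.~Metger and X.~Tan. Incompressibility and spectral gaps of random circuits. arXiv:2406.07478.

\bibitem[Din26]{Din26}
I.~Dinur. New techniques for analyzing differentials with application to AES. IACR ePrint 2025/1326.

\bibitem[DR02]{DR02}
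J.~Daemen and V.~Rijmen. \emph{The Design of Rijndael}. Springer, 2002.

\bibitem[Gao15]{Gao15}
J.~Gao. Quantum union bounds for sequential projective measurements. \emph{Phys. Rev. A} 92, 2015.

\bibitem[GHKO25]{GHKO25}
W.~Gay, W.~He, N.~Kocurek and R.~O'Donnell. Pseudorandomness properties of random reversible circuits. arXiv:2502.07159.

\bibitem[GHP24]{GHP24}
L.~Gretta, W.~He and A.~Pelecanos. More efficient $k$-wise independent permutations from random reversible circuits via log-Sobolev inequalities. arXiv:2406.08499.

\bibitem[Gow96]{Gow96}
W.~T.~Gowers. An almost $m$-wise independent random permutation of the cube. \emph{Combin. Probab. Comput.} 5, 1996.

\bibitem[LaR25]{LaR25}
N.~LaRacuente. Relative entropy decay composition for sequential quantum dynamics and approximate unitary designs. arXiv:2510.08537.

\bibitem[LP17]{LP17}
D.~A.~Levin and Y.~Peres. \emph{Markov Chains and Mixing Times}, second edition. AMS, 2017.

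\bibitem[LPTV23]{LPTV23}
T.~Liu, A.~Pelecanos, S.~Tessaro and V.~Vaikuntanathan. Layout graphs, random walks and the $t$-wise independence of SPN block ciphers. CRYPTO 2023. IACR ePrint 2024/083.

\bibitem[LPTV24]{LPTV24}
T.~Liu, A.~Pelecanos, S.~Tessaro and V.~Vaikuntanathan. How fast does the inverse walk approximate a random permutation? IACR ePrint 2024/1795, version of November 2024.

\bibitem[LTV21]{LTV21}
T.~Liu, S.~Tessaro and V.~Vaikuntanathan. The $t$-wise independence of substitution-permutation networks. CRYPTO 2021. IACR ePrint 2021/507.

\bibitem[PW17]{PW17}
Y.~Polyanskiy and Y.~Wu. Strong data-processing inequalities for channels and Bayesian networks. In \emph{Convexity and Concentration}, Springer, 2017.

\bibitem[SHH25]{SHH25}
T.~Schuster, J.~Haferkamp and H.-Y.~Huang. Random unitaries in extremely low depth. \emph{Science} 389, 2025.

\bibitem[SW08]{SW08}
R.~Sparr and R.~Wernsdorf. Group theoretic properties of Rijndael-like ciphers. \emph{Discrete Appl. Math.} 156, 2008.

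\end{thebibliography}

\end{document}
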